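\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\LS}{\mathrm{LS}}

\begin{document}

\title[Endpoint variational inequalities]{Endpoint variational inequalities for generalized spherical means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $d=2$ we find all $\alpha\in\mathbb C$, $p>1$ and $q>2$ for which the $q$-variation operator of the generalized spherical means of order $\alpha$ is bounded on $L^p(\R^d)$, critical cases included. For $d\geq3$ we do the same when $p>2(d+1)/(d-1)$, and for every $p$ under the local smoothing conjecture. The main step is to remove the $\epsilon$-loss from local smoothing estimates in every dimension $d\ge2$.
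\end{abstract}

\maketitle

\section{Introduction and statement of main results}

For $q\in[1,\infty]$ and a function $a$ on an interval $I\subset(0,\infty)$, put
\[
\|a\|_{v_q(I)}:=\sup\big\|\{a(t_{i+1})-a(t_i)\}_i\big\|_{\ell^q},
\]
where $\{t_i\}$ runs over the finite increasing sequences in $I$. We omit $I$ when $I=(0,\infty)$. Estimates for this quantity are a quantitative form of pointwise convergence. They go back to L\'epingle \cite{Lep} and Bourgain \cite{Bou89}; see \cite{JSW} for their role in harmonic analysis.

Stein's generalized spherical means \cite{Stein76} on $\R^d$, $d\geq2$, are $A_t^\alpha:=m^\alpha(tD)$, where $\alpha\in\mathbb C$ and
\[
m^\alpha(\xi):=\pi^{1-\alpha}|\xi|^{1-d/2-\alpha}J_{d/2+\alpha-1}(2\pi|\xi|).
\]
The kernel of $A_1^\alpha$ is the analytic continuation of $(1-|y|^2)_+^{\alpha-1}/\Gamma(\alpha)$, so it is supported in the unit ball. We study
\[
V_q(\A^\alpha f)(x):=\|t\mapsto A_t^\alpha f(x)\|_{v_q},\qquad M^\alpha f(x):=\sup_{t>0}|A_t^\alpha f(x)|
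\]
for Schwartz functions $f$. Since $A_t^\alpha f\to m^\alpha(0)f$ as $t\to0$, the operators $M^\alpha$ and $V_\infty(\A^\alpha)$ are bounded on the same spaces $L^p$. For results on $M^\alpha$ see \cite{Stein76,Bou86,MYZ,LSSY} and the survey \cite{Ron}. Jones, Seeger and Wright \cite{JSW} treated $V_q(\A^0)$ up to endpoints. Set $p_d:=2d/(d-1)$ and
\[
\alpha(p,q):=\max\Big\{\frac1p,\frac1q\Big\}-\min\Big\{\frac{d-1}2,\frac dp\Big\}.
\]
The following statement is contained in the main theorem of Li, Yang and Zhang \cite[Theorem 1.1]{LYZ}.

\begin{thmA}
Let $q\in(2,\infty]$, and consider the boundedness of $V_q(\A^\alpha)$ on $L^p(\R^d)$.
\begin{enumerate}
\item[(i)] For $1<p<2$, the condition $\Re\alpha>1-d+d/p$ is necessary and sufficient.
\item[(ii)] For $2\le p<\infty$, the condition $\Re\alpha\geq\alpha(p,q)$ is necessary. If $d=2$ or $p\geq2(d+1)/(d-1)$, then $\Re\alpha>\alpha(p,q)$ is sufficient.
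\item[(iii)] For $p=\infty$, it is necessary that $q=\infty$ and $\Re\alpha\geq0$. It is sufficient that $q=\infty$ and either $\Re\alpha>0$ or $\alpha=0$.
\end{enumerate}
\end{thmA}

The positive part of (ii) comes from local smoothing. Write $e(s):=e^{2\pi is}$, $U_t:=e(t|D|)$ and $Uf(x,t):=U_tf(x)$. For $p_d\le p_0<\infty$, we say that $\LS(p_0)$ holds if
\[
\|Uf\|_{L^{p_0}(\R^d\times[1,2])}\lesssim\|(1-\Delta)^{s/2}f\|_{p_0}\quad\text{for all } s>\frac{d-1}2-\frac d{p_0}.
\]
Bourgain and Demeter \cite{BD} proved this for $p_0=2(d+1)/(d-1)$, and Guth, Wang and Zhang \cite{GWZ} for $d=2$ and $p_0=4$. Later improvements by Gan, He, Li and Wu and by X.~Wang are described in \cite{Ron}. A proof of $\LS(p_d)$ for all $d$, which is Sogge's conjecture, has been announced by OpenAI \cite{OAI}; see also \cite{Wang}. As that work is unrefereed, we keep $\LS(p_0)$ as an explicit hypothesis.

Because of the loss in $s$, even $\LS(p_d)$ yields only the open range $\Re\alpha>\alpha(p,q)$ by the known arguments. Two conjectures concern the critical order. Nowak, Roncal and Szarek \cite[Conjecture 1.7]{NRS} predicted from the radial case that $M^\alpha$ is bounded on $L^p$ for $\alpha=(1-d)/p$ and $p>p_d$; this is listed as open in \cite{Ron}. Beltran, Oberlin, Roncal, Seeger and Stovall \cite[Theorem 1.1]{BORSS} showed that $V_{p/d}(\A^0):L^{p,1}\to L^{p,\infty}$ for $p>2d$ and $d\geq3$, and conjectured the same for $d=2$.

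Our main theorem decides what happens at the critical order.

\begin{thm}\label{main}
Let $\alpha\in\mathbb C$, $q\in(2,\infty]$ and $p\in(1,\infty]$.
\begin{enumerate}
\item[(i)] Let $d\geq2$. For $V_q(\A^\alpha)$ to be bounded on $L^p(\R^d)$, one of the following must hold:
\begin{enumerate}
\item[$(\mathrm b_1)$] $1<p<2$ and $\Re\alpha>1-d+d/p$;
\item[$(\mathrm b_2)$] $2\le p\le p_d$ and $\Re\alpha>\max\{1/p,1/q\}-(d-1)/2$;
\item[$(\mathrm b_3)$] $p_d<p<\infty$, $q<p$ and $\Re\alpha>1/q-d/p$;
\item[$(\mathrm b_4)$] $p_d<p<\infty$, $q\geq p$ and $\Re\alpha\geq(1-d)/p$;
\item[$(\mathrm b_5)$] $p=q=\infty$, and $\Re\alpha>0$ or $\alpha=0$.
\end{enumerate}
\item[(ii)] For $d=2$, each of these conditions is sufficient.
\item[(iii)] For $d\geq3$, they are sufficient when $p<2$ or $p>2(d+1)/(d-1)$. They are sufficient for $p>p_0$ if $\LS(p_0)$ holds, and for all $p$ if $\LS(p_d)$ holds.
\end{enumerate}
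\end{thm}

The case $q=\infty$ proves the conjecture of \cite{NRS} in the plane, and reduces it to Sogge's conjecture for $d\geq3$. On the boundary of $(\mathrm b_3)$ there is a sharp substitute for the $L^p$ bound.

\begin{thm}\label{lor}
Assume $\LS(p_0)$. Let $p_0<p<\infty$, $2<q\le p$ and $\Re\alpha=1/q-d/p$. Then
\[
\|V_q(\A^\alpha f)\|_{L^p}\lesssim\|f\|_{L^{p,q}},
\]
and $V_q(\A^\alpha)$ does not map $L^{p,s}$ to $L^{p,\infty}$ for any $s>q$.
\end{thm}

With $\alpha=0$ and \cite{BD,GWZ} we obtain, unconditionally, a stronger form of both the theorem and the conjecture of \cite{BORSS}.

\begin{cor}
For $d\geq2$ and $2d<p<\infty$, the operator $V_{p/d}(\A^0)$ maps $L^{p,p/d}(\R^d)$ to $L^p(\R^d)$, and it is not of weak type $(p,p)$.
\end{cor}

The positive endpoint results rest on an $\epsilon$-removal theorem. Fix a smooth radial function $\beta$ supported in $\{1/2\le|\xi|\le2\}$.

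\begin{thm}\label{els}
Let $d\geq2$ and assume $\LS(p_0)$. Then for $p_0<p<\infty$,
\[
\int_1^\infty\|U_t\beta(D)f\|_p^p\;t^{-(d-1)(p/2-1)}\,dt\lesssim\|f\|_p^p .
\]
\end{thm}

This is a dual form of the inequality behind the radial multiplier theorem of Heo, Nazarov and Seeger \cite{HNS}, who proved it for $d\geq4$ and $p>2(d-1)/(d-3)$. Cladek \cite{Cla} obtained related estimates for $d=3,4$. We know of no earlier result of this kind for $d=2$.

To prove Theorem \ref{els} we count the points where a wave is large. As in \cite{HNS}, the decisive sets of points are one-dimensional. We first show that the spheres attached to such a set can be made non-tangent by deleting a small proportion of each (Lemma \ref{tan}). For $d=2$ this needs a power gain over Wolff's tangency bound \cite{Wolff}, which is exactly borderline here; compare \cite{MO} for well-spaced circles. We get the gain by iterating the high-low method of \cite{GSW}, combined with decoupling as in \cite{G6}. Using the lemma at all scales, we split the wave among small clusters without increasing its energy. Inside the clusters we can afford $\LS(p_0)$. There we use a variant of Tao's selection of sparse balls \cite{Tao}, carried out separately in each light-like slab.

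Section \ref{pre} contains notation and two consequences of $\LS(p_0)$. Theorem \ref{els} is proved in Section \ref{sec-els}, the variational inequalities in Section \ref{suf}, and the negative results in Section \ref{nec}.

We write $A\lesssim B$ for $A\le CB$, where $C$ may depend on $d$, $\alpha$, the exponents and fixed cutoffs. The symbol $\one_E$ denotes an indicator function, $\check m$ an inverse Fourier transform, and $|\cdot|$ or $d\omega$ the normalized measure on $\Sp$.

\section{Preliminaries}\label{pre}

Let $\alpha_d:=\alpha+(d-1)/2$. The asymptotics of Bessel functions \cite[p.~199]{Wat} give
\begin{equation}\label{bes}
m^\alpha(\xi)=|\xi|^{-\alpha_d}\sum_\pm e(\pm|\xi|)\big(c_\pm+r_\pm(|\xi|)\big),\qquad|\xi|\geq1,
\end{equation}
where $c_\pm\neq0$ and $r_\pm$ are symbols of order $-1$. They also show that for $b\in C_c^\infty(0,\infty)$ and $t\geq1$ the kernel of $U_tb(|D|)$ is
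\begin{equation}\label{ker}
c\,t^{-(d-1)/2}\big[\zeta(t-|y|)+O_N\big(t^{-1}(1+|t-|y||)^{-N}\big)\big],
\end{equation}
with $c\neq0$ and $\widehat\zeta(r)=r^{(d-1)/2}b(r)$. If $\widehat h$ is supported in a fixed annulus on which $m$ is smooth, then
\begin{equation}\label{loc}
|U_tm(D)h|\lesssim_N(1+|\cdot|)^{-N}*|U_{t'}h|,\qquad|t-t'|\le2 .
\end{equation}
Call a subset of $\R^{d+1}$ \emph{separated} if it has at most one point in each unit lattice cube. By scaling and \eqref{loc}, $\LS(p_0)$ implies, for $T\geq1$ and separated $Z\subset\R^d\times[T,4T]$,
\begin{equation}\label{dls}
\sum_{z\in Z}|Ub(|D|)f(z)|^{p_0}\lesssim_\epsilon T^{(d-1)(p_0/2-1)+\epsilon}\|f\|_{p_0}^{p_0}.
\end{equation}

For $z=(x,t)\in\R^{d+1}$ and $\omega\in\Sp$ define
\begin{gather*}
y_\omega(z):=x+t\omega,\qquad\pi_\omega(z):=x\cdot\omega+t=y_\omega(z)\cdot\omega,\\
P_\omega(a,b):=\{z:|\pi_\omega(z)|\le a,\ |y_\omega(z)|\le b\}.
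\end{gather*}
The \emph{sphere of} $z$ is $\{y_\omega(z):\omega\in\Sp\}$. We have
\begin{equation}\label{rot}
\begin{aligned}
y_{\omega'}(z)&=y_\omega(z)+t(\omega'-\omega),\\
\pi_{\omega'}(z)&=\pi_\omega(z)+y_\omega(z)\cdot(\omega'-\omega)+\tfrac t2|\omega'-\omega|^2 .
\end{aligned}
\end{equation}
In particular, $P_\omega(a,b)\cap\{|t|\le1\}\subset P_{\omega'}(3a,3b)$ when $|\omega-\omega'|\le b\le a^{1/2}$.

For $0<\kappa\le1$ let $\Theta_\kappa$ be a maximal subset of $\Sp$ with mutual distances at least $\kappa$. Choose the usual real cutoffs $\chi_\theta$, $\theta\in\Theta_\kappa$, homogeneous of degree $0$ and supported where $|\xi/|\xi|-\theta|\le2\kappa$, with $\sum\chi_\theta^2=1$. Let $\Gamma_\theta$ be the part of this sector with $1/8\le|\xi|\le8$. For $\theta\in\Theta_\kappa$ put
\[
|y|_\theta:=|y\cdot\theta|+\kappa|y|,\qquad\|m\|_\theta:=\int|\check m(y)|(1+|y|_\theta)\,dy .
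\]
The norm $\|\cdot\|_\theta$ is submultiplicative. Moreover,
\begin{equation}\label{fine}
|y|_{\theta'}\le5|y|_\theta\quad\text{if }\theta'\in\Theta_{\kappa'},\ \kappa'\le\kappa,\ \Gamma_\theta\cap\Gamma_{\theta'}\neq\emptyset .
\end{equation}
A \emph{$\theta$-bump} is a function $b$ supported in a fixed enlargement of $\Gamma_\theta$, away from the origin, with $|(\theta\cdot\nabla)^i\partial^\gamma b|\lesssim_{i,\gamma}\kappa^{-|\gamma|}$. Integration by parts (see \cite[Chapter IX, \S4]{Stein93}) gives
\begin{equation}\label{pack}
\begin{gathered}
U_tb(D)h(x)=k_t*h(x+t\theta),\qquad\widehat{k_t}(\xi)=b(\xi)e(t(|\xi|-\theta\cdot\xi)),\\
|k_t(y)|\lesssim_N(1+\kappa^2|t|)^N\kappa^{d-1}(1+|y|_\theta)^{-N}.
\end{gathered}
\end{equation}
We also fix radial cutoffs $0\le\beta_k\le1$, $k\geq1$, supported in $\{1/8\le|\xi|\le8\}$. We require that $\beta_1=1$ on $\{1/2\le|\xi|\le2\}$, that $\beta_{k+1}=1$ on the support of $\beta_k$, and that $|\partial^\gamma\beta_k|\lesssim_\gamma2^{k|\gamma|}$.

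The next lemma is the cone decoupling theorem \cite[Theorem 1.2]{BD} followed by H\"older's inequality. One treats each dyadic range of $\pm\xi\cdot\theta$ separately; after rescaling, each standard cap receives $O(K^{d-1})$ of the functions.

\begin{lem}\label{dec}
Let $p_*=2(d+1)/(d-1)$ and $K\geq2$. Suppose that $F_\theta$, $\theta\in\Theta_\kappa$, has Fourier support in
\[
\{(\xi,\xi\cdot\theta+\lambda):K^{-1}\le|\xi\cdot\theta|\le1,\ |\xi-(\xi\cdot\theta)\theta|\le\kappa,\ |\lambda|\le\kappa^2\}.
\]
Then $\|\sum F_\theta\|_{p_*}^{p_*}\lesssim_\epsilon K^{C_0}\kappa^{-2-\epsilon}\sum\|F_\theta\|_{p_*}^{p_*}$, where $C_0=C_0(d)$.
\end{lem}

In the next two lemmas we assume $\LS(p_0)$.

\begin{lem}\label{plane}
Let $\widehat\zeta\in C_c^\infty(\R\setminus\{0\})$, $L\geq1$, and let $Z$ be a separated set of diameter $O(L)$. Then
\[
\sum_{z\in Z}\Big|\int_{\Sp}\int_\R\zeta(\pi_\omega(z)-s)h(s,\omega)\,ds\,d\omega\Big|^{p_0}\lesssim_\epsilon L^\epsilon\|h\|_{p_0}^{p_0}.
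\]
\end{lem}

\begin{proof}
We may assume that $L$ is a large integer and $Z\subset B(0,L)$. By splitting $\zeta$ and conjugating, we may assume $\widehat\zeta$ is supported in $(0,\infty)$. By the decay of $\zeta$, we may assume $h$ is supported in $|s|\le4L$. Let $T=L^{d+4}$, $f((T+s)\omega):=h(s,\omega)$ and $b(r):=r^{-(d-1)/2}\widehat\zeta(r)$. For $z=(x,t)\in Z$ we have
\[
T+t-|x-(T+s)\omega|=\pi_\omega(z)-s+O(L^2/T).
\]
By \eqref{ker}, the double integral is therefore
\[
c'\,T^{-(d-1)/2}Ub(|D|)f(x,T+t)+O(L^3T^{-1}\|h\|_{p_0}).
\]
Now use \eqref{dls}, $\|f\|_{p_0}^{p_0}\approx T^{d-1}\|h\|_{p_0}^{p_0}$ and $\#Z\lesssim L^{d+1}$.
\end{proof}

The second lemma is a Kakeya estimate for spheres, of the kind deduced from local smoothing in \cite{Wolff}. From now on $\phi$ and $\varphi$ are real even Schwartz functions on $\R$. We take $\widehat\phi\in C_c^\infty$ equal to $1$ on $[-1,1]$, and $\varphi\geq\one_{[-2,2]}$ with $\widehat\varphi$ supported in $[-1,1]$.

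\begin{lem}\label{slab}
Let $0<\tau\le1$, $H\geq2$ and $K=H^\tau$. Let $Y\subset\R^{d+1}$ have diameter $O(H)$ and contain $O(r^{1+\tau})$ points in any ball of radius $r\geq1$. Put
\[
n(z,\sigma):=\#\{z'\in Y:|\pi_\sigma(z-z')|\le2K\}.
\]
Then $n(z,\sigma)\le K^{4p_0}$ for all but a proportion $O_\tau(1/K)$ of the pairs $(z,\sigma)\in Y\times\Theta_{1/H}$.
\end{lem}

\begin{proof}
Let $u=p_0'\in(1,2)$, $\phi_r=r^{-1}\phi(\cdot/r)$ and $\mathcal N\psi(s,\omega):=\sum_{z\in Y}\psi(\pi_\omega(z)-s)$. Dualize Lemma \ref{plane}, rescale, and average over the choice of one point of $Y$ in each dyadic cube $Q$ of side $r$. For dyadic $1\le r\le H$ this gives
\[
\|\mathcal N(\phi_r-\phi_{2r})\|_u^u\lesssim H^\epsilon r^{1-u}\sum_Q\#(Y\cap Q)^u\lesssim H^\epsilon K\,\#Y .
\]
For $r\approx H$, the triangle inequality gives $\|\mathcal N\phi_r\|_u^u\lesssim K\#Y$. Summing over $r$ and using $\varphi=\varphi*\phi$, we get $\|\mathcal N\varphi\|_u^u\lesssim_\tau K^2\#Y$.

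Let $W(s,\omega):=\int_{|s'|\le CK}\mathcal N\varphi(s+s',\omega)\,ds'$. Then $n(z,\sigma)\le W(s,\omega)$ whenever $|\omega-\sigma|\le1/H$ and $|s-\pi_\omega(z)|\le1$. Hence
\[
H^{1-d}\sum_{z,\sigma}n(z,\sigma)^{u-1}\lesssim\iint W^{u-1}\,\mathcal N\varphi\lesssim K^3\#Y .
\]
Since $p_0(u-1)>1$, Chebyshev's inequality finishes the proof.
\end{proof}

\section{The endpoint local smoothing estimate}\label{sec-els}

We begin with the geometric lemma. Neither it nor Proposition \ref{bessel} uses $\LS(p_0)$.

\begin{lem}\label{tan}
There is $\eta=\eta(d)\in(0,1/100)$ such that the following holds for all small $\delta>0$. Let $Y\subset\R^{d+1}$ have diameter at most $1$ and at most $\delta^{-1-\eta}$ points, and let $\nu$ be a finite measure on $Y$. Then there are sets $\Omega_z\subset\Sp$, $z\in Y$, whose closed $\delta^{1/2}$-neighborhoods $\Omega_z^*$ satisfy
\[
\sum_{z\in Y}\nu(\{z\})|\Omega_z^*|\le\delta^\eta\nu(Y),
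\]
and such that $|z-z'|<\delta^\eta$ whenever $z,z'\in Y$ and $z-z'\in P_\theta(\delta,\delta^{1/2})$ for some $\theta\notin\Omega_z\cup\Omega_{z'}$.
\end{lem}

\begin{proof}
Normalize $\nu(Y)=1$. Let $C_1=C_0+2$, and define $K$, $\gamma$ and $\eta$ by
\[
K^{C_1+2}=\delta^{-1/20},\qquad\gamma=K^{-1/30}=\delta^{2\eta}.
\]
Given $(z,\omega)\in Y\times\Sp$, write $M(a,b):=\nu(z+P_\omega(a,b))$ and $M(a):=M(a,a^{1/2})$. Let $M'(a,b)$ be the part of $M(a,b)$ coming from points at distance at least $\delta^\eta/2$ from $z$. Call $(z,\omega)$ \emph{good} if the following three conditions hold.
\begin{enumerate}
\item[(G0)] $\nu(\{z\})\geq\delta^{1+3\eta}$.
\item[(G1)] $M'(a,b)\le\gamma^{-2}ba^{-1/2}M(9a)$ for all dyadic $a,b$ with $\delta^{1/2}\le b\le a^{1/2}\le1$.
\item[(G2)] For all dyadic $a\in[\delta^{9/10},\delta^{1/10}]$,
\[
M(a)\le\max\big\{(\gamma K)^{-1}M(2Ka,100a^{1/2}),\ K^{C_1}\nu(B(z,a))\big\}.
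\]
\end{enumerate}
We claim that the other pairs have $\nu\times d\omega$ measure $O(\gamma\log^2(1/\delta))$, which is at most $\delta^\eta$. Clearly (G0) fails on a set of measure at most $\gamma$.

For (G1), fix $z,a,b$, and cut $\Sp$ into cells of diameter at most $a^{1/2}$ and measure $\approx a^{(d-1)/2}$. By \eqref{rot}, a point counted in $M'(a,b)$ for one $\omega$ in a cell is counted in $M(9a)$ for every $\omega$ in that cell. If $|v|\geq\delta^\eta/2$, the directions with $|y_\omega(v)|\le b$ lie in a cap of radius $O(\delta^{-\eta}b)$. So the mean of $M'(a,b)$ over a cell is at most $C\delta^{-\eta}ba^{-1/2}$ times the minimum of $M(9a)$ there. Thus the inequality in (G1) fails for a proportion $O(\gamma)$ of the directions.

For (G2), fix $a$ and a dyadic $m\in[\delta^2,1]$. Let $\mathcal B$ be the set of pairs with $m\le M(a)<2m$ for which the inequality fails. Put $\kappa=a^{1/2}\le1/K$. Dilate by $1/a$ and translate, so that $Y\subset B(0,\kappa^{-2})$. For $(z,\omega)\in\mathcal B$ we now have
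\begin{equation}\label{badp}
\begin{gathered}
\nu(z+P_\omega(1,1/\kappa))\geq m,\qquad\nu(z+P_\omega(2K,100/\kappa))<2\gamma Km,\\
\nu(B(z,1))<2K^{-C_1}m .
\end{gathered}
\end{equation}
For $\theta\in\Theta_\kappa$, let $Y_\theta$ consist of those $z$ with $(z,\omega)\in\mathcal B$ for some $|\omega-\theta|\le\kappa$. Measuring distance in $\R^d$ by $|\cdot|_\theta$, let $E_\theta$ be the $10$-neighborhood of $y_\theta(Y_\theta)$. Take a maximal subset of $y_\theta(Y_\theta)$ with mutual distances greater than $10$. The balls of radius $20$ about its points cover $E_\theta$. The balls of radius $5$ are disjoint, and by \eqref{rot} their preimages under $y_\theta$ have mass at least $m$. Hence $|E_\theta|\lesssim\kappa^{1-d}/m$. By the second inequality in \eqref{badp}, a segment of length $K$ parallel to $\theta$ meets at most $2\gamma K$ of the larger balls. So it meets $E_\theta$ in length $O(\gamma K)$.

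Let $h_\theta=\one_{E_\theta}*\varphi_\theta$. Here $\varphi_\theta\geq0$ is a fixed Schwartz function of integral $1$, rescaled to have Fourier support in $\{|\xi\cdot\theta|\le1,\ |\xi-(\xi\cdot\theta)\theta|\le\kappa\}$. Then $h_\theta\geq0$, and $h_\theta\circ y_\theta\gtrsim1$ on $B(z,1)$ for $z\in Y_\theta$. The function
\[
h_\theta^{\rm lo}(y):=\int h_\theta(y-Ks\theta)\phi(s)\,ds
\]
is $O(\gamma)$ everywhere. Put
\[
F_\theta(z):=\varphi(\kappa^2t)(h_\theta-h_\theta^{\rm lo})(y_\theta(z)),\qquad F:=\kappa^{d-1}\sum_\theta F_\theta .
\]
Since $\|F_\theta\|_{p_*}^{p_*}\lesssim\kappa^{-d-1}/m$, Lemma \ref{dec} gives
\[
\|F\|_{p_*}^{p_*}\lesssim\kappa^{2(d+1)}K^{C_0}\kappa^{-2-\epsilon}\kappa^{1-d}\kappa^{-d-1}/m\lesssim K^{C_0+1}/m .
\]
If $|\{\omega:(z,\omega)\in\mathcal B\}|\geq C\gamma$ with $C$ large, then $F\geq\gamma$ on $B(z,1)$. Such points $z$ are therefore covered by $O(\gamma^{-p_*}K^{C_0+1}/m)$ unit balls centered among them. By \eqref{badp}, their total mass is $O(\gamma^{-p_*}/K)=O(\gamma)$. So $\mathcal B$ has measure $O(\gamma)$, and the claim follows.

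Return to the original scale. Let $\Omega_z$ be the set of $\theta$ such that no $(z,\omega)$ with $|\omega-\theta|\le\delta^{1/2}$ is good. The bound for $\Omega_z^*$ follows from the claim. Suppose that $\theta\notin\Omega_z\cup\Omega_{z'}$, $z-z'\in P_\theta(\delta,\delta^{1/2})$ and $|z-z'|\geq\delta^\eta$. Choose good pairs $(z,\omega)$ and $(z',\omega')$ with $\omega,\omega'$ within $\delta^{1/2}$ of $\theta$.

Let $\delta^{1/2}\le b\le a^{1/2}\ll1$. By \eqref{rot}, the sets $z+P_\omega(a,b)$ and $z'+P_{\omega'}(a,b)$, intersected with $Y$, contain one another after $a,b$ are multiplied by constants. Every point is at distance at least $\delta^\eta/2$ from $z$ or from $z'$. So (G1) for both pairs gives, at $(z,\omega)$,
\[
M(a,b)\lesssim\gamma^{-2}ba^{-1/2}M(Ca).
\]
For $a$ as in (G2), it follows that
\begin{gather*}
M(2Ka,100a^{1/2})\lesssim\gamma^{-2}K^{-1/2}M(CKa),\\
\nu(B(z,a))\le M(2a,2\max\{a,\delta^{1/2}\})\lesssim\gamma^{-2}\delta^{1/20}M(Ca).
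\end{gather*}
Then (G2) gives $M(a)\lesssim K^{-7/5}M(CKa)$. Hence $M(a)\le K_1^{-4/3}M(K_1a)$ for a dyadic $K_1\approx K$. Iterating from $a\approx\delta^{9/10}$ until $a>\delta^{1/10}$, we obtain $\nu(\{z\})\lesssim\delta^{16/15}$. This contradicts (G0).
\end{proof}

An inversion extends the lemma to spheres of arbitrarily large radius. Let $\eta':=\eta/(5d)$.

\begin{cor}\label{inv}
Let $\delta$ be small and let $B\subset\R^d$ be a ball of radius $10d$. Let $Y$ be a set of at most $\delta^{-1-\eta'}$ points $z=(x,t)$, $t\geq1$, whose spheres meet $B$. There are sets $\Omega_z\subset\Sp$ with $\sum_{z\in Y}t^{d-1}|\Omega_z|\le\delta^{\eta'}\#Y$ and the following property. Suppose that $z,z'\in Y$, $t\le2$, $t'\geq4$, that $y=y_\omega(z)$ and $y'=y_{\omega'}(z')$ lie in $B$, and that
\begin{equation}\label{contact}
|\omega-\omega'|\le\delta^{1/2},\qquad|y-y'|\le\delta^{1/2},\qquad|(y-y')\cdot\omega|\le\delta .
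\end{equation}
Then $\omega\in\Omega_z$ or $\omega'\in\Omega_{z'}$.
\end{cor}

\begin{proof}
Let $\gamma=\delta^{\eta/(4d)}$. By Fubini's theorem we can place the origin at distance between $1$ and $2$ from $B$ so that only $O(\gamma\#Y)$ spheres pass within $\gamma$ of it. For these spheres let $\Omega_z=\{\omega:y_\omega(z)\in B\}$. For the others, with $y=y_\omega(z)$, put
\[
\tilde z=(\tilde x,\tilde t):=\frac z{|x|^2-t^2},\qquad\tilde\omega:=\omega-\frac{2(y\cdot\omega)y}{|y|^2}.
\]
Then $|\tilde z|\le1/\gamma$ and $|\tilde t|\gtrsim1$. From $|x|^2-t^2=|y|^2-2ty\cdot\omega$ we get
\[
y_{\tilde\omega}(\tilde z)=\Phi(y):=y/|y|^2,\qquad1/\tilde t=|y|^2/t-2y\cdot\omega .
\]
Apply Lemma \ref{tan} to the points $\gamma\tilde z/2$, with counting measure and with $\delta_1=C\delta$ in place of $\delta$. Call the resulting sets $\widetilde\Omega_z$, and define
\[
\Omega_z:=\{\omega:y_\omega(z)\in B,\ \tilde\omega\in\widetilde\Omega_z^*\}.
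\]
As $\Phi$ is bi-Lipschitz on $B$, we have $t^{d-1}|\Omega_z|\lesssim\gamma^{1-d}|\widetilde\Omega_z^*|$. This gives the bound for the sum.

Assume \eqref{contact} with $\omega\notin\Omega_z$ and $\omega'\notin\Omega_{z'}$. Then $|\tilde\omega-\tilde\omega'|\le\delta_1^{1/2}$, so $\tilde\omega\notin\widetilde\Omega_z\cup\widetilde\Omega_{z'}$. The map $|y|^2D\Phi(y)$ is the reflection taking $\omega$ to $\tilde\omega$. Hence $\Phi(y)-\Phi(y')$ is $O(\delta^{1/2})$, and its component along $\tilde\omega$ is $O(\delta)$. By \eqref{rot}, $\gamma(\tilde z-\tilde z')/2\in P_{\tilde\omega}(\delta_1,\delta_1^{1/2})$. The lemma gives $\gamma|\tilde z-\tilde z'|\lesssim\delta^\eta$. But $|1/\tilde t-1/\tilde t'|\geq1/4-O(\delta^{1/2})$, so $|\tilde t-\tilde t'|\gtrsim1$, a contradiction.
\end{proof}

We call $g\in L^2(\R^d)$ \emph{$R$-admissible} if
\begin{equation}\label{adm}
|Um(D)g(x,t)|\lesssim(1+|t|/R)^{d+1}\kappa^{d-1}\|\check m\|_1
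\end{equation}
for all $\kappa\in[R^{-1/2},1]$, $\theta\in\Theta_\kappa$ and $m$ supported in $\Gamma_\theta$. The implicit constant is regarded as fixed. By \eqref{pack}, the function
\begin{equation}\label{ex}
g=R^{-(d-1)/2}\sum_{\vartheta\in\Theta_{R^{-1/2}}}(\beta_1\chi_\vartheta)(D)h_\vartheta,\qquad h_\vartheta\in L^2,\quad|h_\vartheta|\lesssim1,
\end{equation}
is $R$-admissible, since only $O((\kappa^2R)^{(d-1)/2})$ terms have frequencies in $\Gamma_\theta$. In the next two propositions $g$ is $R$-admissible, and $X$ is a finite subset of $Q_0\times[R,2R]$, where $Q_0$ is a cube of side $R$.

\begin{prop}\label{bessel}
Let $R^{-1/2}\le\kappa\le1$, and suppose that $X$ has at most $r^{1+\eta/2}$ points in any ball of radius $r\geq\kappa^{-2}$. For $\theta\in\Theta_\kappa$ let $m_\theta$ be supported in $\Gamma_\theta\cap\{1/2\le|\xi|\le2\}$, with $\|m_\theta\|_\theta\le1$. Let $Z_\theta\subset X$ satisfy
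\[
\#\{z'\in Z_\theta:|z-z'|\le\kappa^{-2},\ z-z'\in P_\theta(1,1/\kappa)\}\le M\qquad(z\in Z_\theta).
\]
Then, with $\eta_1:=\eta/20$,
\[
\kappa^{1-d}\sum_\theta\sum_{z\in Z_\theta}|Um_\theta(D)g(z)|^2\lesssim M\|g\|_2^2+\kappa^{\eta_1}\#X .
\]
\end{prop}

\begin{proof}
The left side is $O(\#X)$ by \eqref{adm}, so we may assume $\kappa$ is small. We may also assume $X$ has diameter at most $R$. Let $\rho_0=\kappa^{-2}$ and $\rho_k=\min\{\rho_{k-1}^{1+\eta_1},R\}$, and stop when $\rho_n=R$. Put $\kappa_k=\rho_k^{-1/2}$ and $W_k=\rho_k^{\eta_1}$.

\emph{Step 1: splitting $g$.} The only cluster of generation $n$ is $X$. Let $Y$ be a cluster of generation $k\geq1$; it has diameter at most $\rho_k$. Cut it by a grid of cubes of diameter $\rho_{k-1}$. The pieces are its children. Place the grid so that only $O(\#Y/W_k)$ points of $Y$ lie within $\rho_k/W_k^2$ of a face.

Apply Lemma \ref{tan} to $Y/\rho_k$, with counting measure and $\delta=4W_k^2/\rho_k$. This is allowed because $\#Y\le\rho_k^{1+\eta/2}\le\delta^{-1-\eta}$. Say that $(z,\vartheta)\in Y\times\Theta_{\kappa_k}$ is \emph{kept} if $z$ is not within $\rho_k/W_k^2$ of a face and $\vartheta\notin\Omega_z$. Since $\kappa_k\le\delta^{1/2}$, all but a proportion $O(1/W_k)$ of the pairs are kept.

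Let $t_Y$ be the time coordinate of some point of $Y$. For a child $Y'$ put
\[
E_{Y',\vartheta}:=\bigcup_{z\in Y',\ (z,\vartheta)\text{ kept}}\{y:|y-x-(t-t_Y)\vartheta|_\vartheta\le W_k\}.
\]
If the sets belonging to $z$ and $z'$ meet, then $(z-z')/\rho_k\in P_\vartheta(\delta,\delta^{1/2})$. Hence $|z-z'|<\rho_k\delta^\eta\le\rho_k/W_k^2$, and $z,z'$ lie in the same child. So for fixed $\vartheta$ the sets $E_{Y',\vartheta}$ are disjoint. With $b_\vartheta=\beta_k\chi_\vartheta$, define
\[
\Pi_{Y'}:=U_{-t_Y}\sum_{\vartheta\in\Theta_{\kappa_k}}b_\vartheta(D)\one_{E_{Y',\vartheta}}b_\vartheta(D)U_{t_Y}.
\]
Since $\sum b_\vartheta^2\le1$, we have
\[
\sum_{Y'}\|\Pi_{Y'}h\|_2^2\le\sum_{Y',\vartheta}\|\one_{E_{Y',\vartheta}}b_\vartheta(D)U_{t_Y}h\|_2^2\le\|h\|_2^2 .
\]
It is essential that the constant is $1$, as $n$ is unbounded. Setting $g_X=g$ and $g_{Y'}=\Pi_{Y'}g_Y$, we get
\begin{equation}\label{energy}
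\sum_{Y\text{ of generation }0}\|g_Y\|_2^2\le\|g\|_2^2 .
\end{equation}

\emph{Step 2: the values on $X$ change little.} Let $Y_k(z)$ be the cluster of generation $k$ containing $z$. We claim that
\begin{equation}\label{change}
\sum_{z\in X}\sum_{\theta\in\Theta_\kappa}|Um_\theta(D)(g-g_{Y_0(z)})(z)|\lesssim\kappa^{\eta_1}\#X .
\end{equation}
Fix $z=(x,t)$. The inner sum equals $Um^0(D)(g-g_{Y_0})(z)$, where $m^0=\sum c_\theta m_\theta$ with suitable $|c_\theta|=1$. Given $m^{k-1}$, put $s=t-t_{Y_k}$ and define, for $\vartheta\in\Theta_{\kappa_k}$,
\begin{gather*}
\psi_\vartheta(\xi)=b_\vartheta(\xi)e(s(|\xi|-\vartheta\cdot\xi)),\qquad\widehat{G_\vartheta}=m^{k-1}\psi_\vartheta,\\
G_\vartheta'(y)=G_\vartheta(y)\one_{E_{Y_{k-1},\vartheta}}(x+s\vartheta-y),\qquad m^k=\sum_\vartheta\overline{\psi_\vartheta}\,\widehat{G_\vartheta'} .
\end{gather*}
Writing out the convolutions as in \eqref{pack} shows that
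\[
Um^{k-1}(D)\Pi_{Y_{k-1}}h(z)=Um^k(D)h(z)\quad\text{for all }h .
\]
Thus $Um^0(D)g_{Y_0}(z)=Um^n(D)g(z)$. Also $m^{k-1}=\sum\overline{\psi_\vartheta}\,\widehat{G_\vartheta}$, because $\beta_k=1$ on the support of $m^{k-1}$.

As $|s|\le\kappa_k^{-2}$, both $\|\psi_\vartheta\|_\vartheta$ and $\|\overline{\psi_\vartheta}\|_\vartheta$ are at most $2^{Ck}$. Only $O(1)$ terms of $m^{k-1}$ meet $\Gamma_\vartheta$. So \eqref{fine}, $|G'_\vartheta|\le|G_\vartheta|$ and induction give $\|\widehat{G_\vartheta}\|_\vartheta\le2^{Ck^2}$. It follows that $\|G_\vartheta-G_\vartheta'\|_1$ is always at most $2^{Ck^2}$, and is at most $2^{Ck^2}/W_k$ if $(z,\vartheta)$ is kept. Applying \eqref{adm} at scale $\kappa_k$, we find
\[
\sum_{z\in X}|U(m^k-m^{k-1})(D)g(z)|\lesssim2^{Ck^2}W_k^{-1}\#X ,
\]
where the multipliers depend on $z$. Since $\rho_k\geq\rho_0^{(1+\eta_1)^{k-1}}$, the sum over $k$ is $O(\rho_0^{-\eta_1/2}\#X)$. This is \eqref{change}.

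\emph{Step 3: conclusion.} Let $Y$ have generation $0$, and put $G=U_{t_Y}m_\theta(D)g_Y$. By \eqref{pack}, for $z\in Y$,
\[
|Um_\theta(D)g_Y(z)|^2\lesssim\kappa^{d-1}\int|G(y)|^2(1+|y-x-(t-t_Y)\theta|_\theta)^{-N}dy .
\]
The sum over $z\in Z_\theta\cap Y$ is $O(M\kappa^{d-1}\|m_\theta(D)g_Y\|_2^2)$. Sum over $\theta$ and $Y$ using \eqref{energy}. To pass from $g_Y$ to $g$, use \eqref{change}, \eqref{adm} and the inequality $|a|^2\le4|b|^2+2|a||a-b|$.
\end{proof}

For the rest of this section we assume $\LS(p_0)$.

\begin{prop}\label{one}
For each $\epsilon>0$ there is $N$ such that the following holds when $K\geq N$ and $R\geq K^N$. Suppose that $X$ is separated and has at most $Kr$ points in any ball of radius $r\geq K$. Suppose that $|U\beta(D)g|\geq\mu$ on $X$, where $\mu^{p_0}\geq1/K$. Then
\[
\mu^{p_0}\#X\lesssim_\epsilon K^\epsilon\|g\|_2^2 .
\]
\end{prop}

\begin{proof}
We may assume $K$ is a power of $2$. Fix an integer $b\geq10/\eta$ and a large integer $J$; constants may depend on $J$. Put
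\[
H_j=K^{b^j}\quad(0\le j\le J),\qquad H=H_J,\qquad\tau=b^{-J},\qquad S=K^{1/J}.
\]

\emph{Step 1: the basic scale.} Cover $X$ by dyadic cubes of sides $\ell\geq H$ so as to minimize $\sum\ell^{1+\tau}$. By minimality, a cube $Q$ of the cover satisfies
\[
\ell^{1+\tau}\le H^{1+\tau}\#(X\cap Q)\lesssim H^2K\ell ,
\]
so $\ell\le K^{C_J}$. Minimality also shows that a dyadic cube of side $r\ell$ contains at most $r^{1+\tau}$ cubes of the cover of side $\ell$.

At the cost of a factor $O(\log^2K)$, we pass to a subset of $X$ covered by a family $\mathcal Q$ of these cubes, all of one side $L\in[H,K^{C_J}]$ and all containing comparable numbers of points. Put $L_j=H_jL$ and $\kappa_j=1/(KL_j)$, and take $N$ so large that $\kappa_j\geq R^{-1/2}$. Let $B_j(z)$ be the dyadic cube of side $L_j$ containing $z$. We write $z_B$ for the center of a cube $B$.

\emph{Step 2: a scale for each point and direction.} For $\sigma\in\Theta_{1/H}$, divide $\R^{d+1}$ into slabs by cutting the range of $\pi_\sigma$ into intervals of length $KL$. Let $n_j(z,\sigma)$ be the number of cubes of $\mathcal Q$ that lie in $B_j(z)$ and meet the slab of $z$. Call $(z,\sigma)\in X\times\Theta_{1/H}$ \emph{regular} if $n_J(z,\sigma)\le K^{4p_0}$ and $\pi_\sigma(z)$ is at distance more than $CL$ from the cuts, with $C$ large. Choose the cuts by averaging, and apply Lemma \ref{slab} to the rescaled centers of $\mathcal Q$ in each cube of side $L_J$. Then all but a proportion $O(1/K)$ of the pairs are regular.

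Let $j(z,\sigma)$ be the largest $j<J$ with $n_{j+1}\le K^{4p_0/J}n_j$, if there is one. There is one for every regular pair, since $n_0\geq1$. The definition gives two properties.
\begin{enumerate}
\item[(P1)] If $j(z,\sigma)=j$, then $j(z',\sigma)=j$ for every $z'\in X\cap B_j(z)$ in the slab of $z$.
\item[(P2)] Within one slab and one dyadic cube of side $L_{j+1}$, the points with $j(z,\sigma)=j$ occupy at most $K^{4p_0/J}$ dyadic cubes of side $L_j$.
\end{enumerate}

\emph{Step 3: distant cubes.} Fix $j<J$. For each dyadic $D$ with $L_{j+1}\le D\le4\kappa_j^{-2}$, take boundedly overlapping balls of diameter $4D$ such that any two points at distance at most $D$ lie in one of them. In each ball, rescaled to diameter $1$, apply Lemma \ref{tan} with $\delta=CL_j/D$ to the centers of the cubes $B=B_j(z)$, $z\in X$, with weights $\#(X\cap B)$. This is allowed: since $1/\delta\gtrsim H_j^{b-1}$, the number of centers is
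\[
O\big((H_j/\delta)^{1+\tau}\big)=O\big(\delta^{-(b+1)/(b-1)}\big).
\]
For $\theta\in\Theta_{\kappa_j}$, call $(B,\theta)$ \emph{free} if $\theta$ lies in none of the resulting sets $\Omega_{z_B}$. We have $\kappa_j\le\delta^{1/2}$ and $\sum_D\delta^\eta\lesssim1/K$. So $(B_j(z),\theta)$ is free for all but a proportion $O(1/K)$ of the pairs $(z,\theta)$. Since $P_\theta(C'L_j,C'KL_j)\subset4D\,P_\theta(\delta,\delta^{1/2})$ when $C\geq C'$, the lemma also gives the following.
\begin{enumerate}
\item[(P3)] If $(B_j(z),\theta)$ and $(B_j(z'),\theta)$ are free, $|z-z'|\le\kappa_j^{-2}$ and $z-z'\in P_\theta(1,1/\kappa_j)$, then $|z-z'|\lesssim L_{j+1}$.
\end{enumerate}

\emph{Step 4: approximation by plane waves.} Consider pairs $\sigma\in\Theta_{1/H}$, $\theta\in\Theta_{\kappa_j}$ with $|\sigma-\theta|\le4/H$. Each $\theta$ occurs in $O(1)$ pairs. Put
\[
a_{\sigma,\theta}:=\kappa_j^{1-d}\,U(\beta\chi_\sigma^2\chi_\theta^2)(D)g .
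\]
For every $j$ we have $U(\beta\chi_\sigma^2)(D)g=\kappa_j^{d-1}\sum_\theta a_{\sigma,\theta}$. By \eqref{adm}, $|a_{\sigma,\theta}|\lesssim(1+|t|/R)^{d+1}$. If $|v|\lesssim L_j$, then $K[e(v\cdot(\xi-|\xi|\theta))-1]\beta\chi_\sigma^2\chi_\theta^2$ is a $\theta$-bump. Hence, for $z\in X$, $B=B_j(z)$ and $|s|\le R$,
\begin{equation}\label{ridge}
a_{\sigma,\theta}(z+(0,s))=a_{\sigma,\theta}\big(z_B+(0,\pi_\theta(z-z_B)+s)\big)+O(1/K).
\end{equation}

Say that $z\in X$ is \emph{chosen} for $(\sigma,\theta)$ if $j(z,\sigma)=j$ and $(B_j(z),\theta)$ is free. Let $I_{B,\sigma,\theta}$ be the $S$-neighborhood of the set of values $\pi_\theta(z-z_B)$ at chosen points $z\in B$. Let $\lambda_\theta$ be the indicator of the cap $|\omega-\theta|<\kappa_j/2$, divided by its measure. Take $\widehat\zeta\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/2,2]$, and define
\begin{align*}
h_B(s,\omega)&:=\kappa_j^{d-1}\sum_{\sigma,\theta}\lambda_\theta(\omega)\one_{I_{B,\sigma,\theta}}(s)\,a_{\sigma,\theta}(z_B+(0,s)),\\
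v_j(z)&:=\iint\zeta(\pi_\omega(z-z_B)-s)h_B(s,\omega)\,ds\,d\omega,\qquad B=B_j(z).
\end{align*}
Then $|h_B|\lesssim1$. Consider the contribution of $(\sigma,\theta)$ to $v_j(z)$, divided by $\kappa_j^{d-1}$. It is always $O(1)$, and replacing $\pi_\omega$ by $\pi_\theta$ changes it by $O(1/K)$.

If $z$ is chosen, the contribution is $a_{\sigma,\theta}(z)+O(1/K)$. Indeed, convolution with $\zeta$ in time reproduces $a_{\sigma,\theta}$, the tails beyond $S$ are $O(S^{-J})$, and \eqref{ridge} applies.

If $z$ is not chosen and $(z,\sigma)$ is regular, the contribution is $O(1/K)$. Indeed, by (P1), any chosen $z'\in B$ lies in another slab, so $|\pi_\theta(z-z')|\geq L\geq2S$.

Together with the bounds on the exceptional pairs in Steps 2 and 3, this gives
\[
\sum_{z\in X}\Big|U\beta(D)g(z)-\sum_{j<J}v_j(z)\Big|\lesssim\#X/K .
\]
As $\mu\geq K^{-1/2}$, H\"older's inequality and Lemma \ref{plane} yield
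\begin{equation}\label{red}
\mu^{p_0}\#X\lesssim\sum_j\sum_{z\in X}|v_j(z)|^{p_0}\lesssim S\sum_j\sum_B\|h_B\|_2^2 .
\end{equation}
Here we used $L_j\le K^{C_J}$ to bound the loss in Lemma \ref{plane} by $S$.

\emph{Step 5: orthogonality.} Fix $j$. In each $B$ take a maximal set of chosen points whose values of $\pi_\theta$ differ by at least $1$. Let $Z_{\sigma,\theta}$ be the union of these sets. By \eqref{ridge},
\[
\sum_B\|h_B\|_2^2\lesssim\int_{|s|\le2S}\kappa_j^{d-1}\sum_{\sigma,\theta}\sum_{z\in Z_{\sigma,\theta}}|a_{\sigma,\theta}(z+(0,s))|^2ds+SK^{-2}\#X .
\]
Let $z,z'\in Z_{\sigma,\theta}$ be as in (P3). Then $|z-z'|\lesssim L_{j+1}\le HL$, so $|\pi_\sigma(z-z')|\lesssim L$. For fixed $z$, such points $z'$ lie in $O(1)$ slabs and $O(1)$ cubes of side $L_{j+1}$. At most three lie in each $B$. By (P2), there are $O(K^{4p_0/J})$ of them.

Now apply Proposition \ref{bessel}, $O(1)$ times, with $\kappa=\kappa_j$ and the multipliers $e(s|\xi|)\beta\chi_\sigma^2\chi_\theta^2$, whose norms $\|\cdot\|_\theta$ are $O(S)$. Since $\kappa_j\le1/H$, its counting hypothesis holds and $\kappa_j^{\eta_1}\le K^{-2}$ for $J\geq2$. From \eqref{red} we obtain
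\[
\mu^{p_0}\#X\lesssim K^{(4p_0+4)/J}\|g\|_2^2+K^{4/J-2}\#X .
\]
For $J$ and then $N$ large, the last term is absorbed and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{els}]
Let $Tf(z):=t^{-(d-1)/2}U\beta(D)f(z)$ for $t\geq1$. By \eqref{ker}, $T$ is bounded on $L^\infty$. Put $\|X\|:=\sum_{z\in X}t^{d-1}$. Fix $p>p_0$ and $R_*<\infty$. Let $A\geq1$ be the least constant such that
\begin{equation}\label{rwt}
\|X\|\le A\mu^{-p}\|f\|_2^2
\end{equation}
whenever $|f|\le1$, $0<\mu\le1$, and $X\subset\R^d\times[1,R_*]$ is a finite separated set on which $|Tf|\geq\mu$. By \eqref{dls}, $A<\infty$. We shall bound $A$ independently of $R_*$. Then $T$ is of restricted weak type $(p,p)$ into $t^{d-1}dx\,dt$ for all $p>p_0$, and real interpolation proves the theorem.

Fix $f,\mu,X$ as above. Let $\epsilon=\min\{1/2,1-p_0/p\}$ and $K=C_2A\mu^{-p}$, where $C_2$ is large. The implicit constants below do not depend on $C_2$. Write $X_R=X\cap\{R\le t<2R\}$ for dyadic $R$. Losing a factor $2$, we may assume that the ratio of any two values of $R$ that occur is a power of $4$.

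Let $z\in X_R$ and $K\le r\lesssim R$. By \eqref{ker}, the part of $f$ at distance more than $3r$ from the sphere of $z$ contributes $O(1/r)$, hence at most $\mu/2$, to $Tf$ on $X_R\cap B(z,r)$. Applying \eqref{rwt} to the rest of $f$ gives $\#(X_R\cap B(z,r))\lesssim A\mu^{-p}r$. So the part of $X_R$ over any cube of side $R$ satisfies the counting hypothesis of Proposition \ref{one}.

Let $N\geq20d/\eta'$ be as in that proposition. By \eqref{dls},
\begin{equation}\label{small}
\mu^{p_0}\sum_{R\le K^N}\|X_R\|\lesssim K^\epsilon\|f\|_2^2 .
\end{equation}
Now let $R>K^N$, and put $W=R^{\eta'/(20d)}\geq K$ and $\delta=W^4/R$. For a dyadic cube $Q\subset\R^d$ of side $R$, let $Q^*$ be the concentric ball of radius $10dR$, and let $X_Q=X_R\cap(Q\times\R)$. Let $X^Q$ consist of the points of $X$ with $t\geq4R$ whose spheres meet $Q^*$. Comparing areas gives
\begin{equation}\label{area}
R^{d-1}\sum_Q(\#X_Q+\#X^Q)\lesssim\|X\| .
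\end{equation}
Call $Q$ \emph{light} if $\#X^Q\le R^{1+\eta'/2}$. If $Q$ is not light, then $\#X_Q\lesssim KR\le\#X^Q/W$. If $Q$ is light, apply Corollary \ref{inv} to $(X_Q\cup X^Q)/R$ and $Q^*/R$. By \eqref{area}, the resulting sets $\Omega_z^Q$ satisfy
\begin{equation}\label{exc}
\sum_{Q\text{ light}}\ \sum_{z\in X_Q\cup X^Q}t^{d-1}|\Omega_z^Q|\lesssim\delta^{\eta'}\|X\|\le W^{-10d}\|X\| .
\end{equation}

For $z\in X_Q$ and $\vartheta\in\Theta_{R^{-1/2}}$, call $(z,\vartheta)$ \emph{kept} if $Q$ is light and some $\omega\notin\Omega_z^Q$ lies within $R^{-1/2}$ of $\vartheta$. Let $E_{Q,\vartheta}$ be the union of the sets $\{y:|y-y_\vartheta(z)|_\vartheta\le K\}$ over the kept pairs. With $b_\vartheta=\beta_1\chi_\vartheta$, put
\[
F_Q:=\sum_\vartheta b_\vartheta(D)\one_{E_{Q,\vartheta}}b_\vartheta(D)f,\qquad\mathcal E_Q:=\langle F_Q,f\rangle=\sum_\vartheta\|\one_{E_{Q,\vartheta}}b_\vartheta(D)f\|_2^2 .
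\]
Then $\|F_Q\|_2^2\le\mathcal E_Q$. For $z\in X_Q$ we have
\[
T(f-F_Q)(z)=t^{-(d-1)/2}\sum_\vartheta U(\beta b_\vartheta)(D)\big[(1-\one_{E_{Q,\vartheta}})b_\vartheta(D)f\big](z).
\]
By \eqref{pack}, each term of the sum is $O(1)$, and it is $O(1/K)$ if $(z,\vartheta)$ is kept. So \eqref{area} and \eqref{exc} give
\[
\sum_Q\sum_{z\in X_Q}t^{d-1}|T(f-F_Q)(z)|\lesssim\|X_R\|/K+\|X\|/W .
\]
The sum over $R>K^N$ is $O(\|X\|/K)$. Hence $|TF_Q(z)|\geq\mu/2$ outside a set of points of total weight at most $\|X\|/2$. The function $R^{-(d-1)/2}F_Q$ has the form \eqref{ex}. Applying Proposition \ref{one} to it and using \eqref{small}, we get
\begin{equation}\label{almost}
\mu^{p_0}\|X\|\lesssim K^\epsilon(\|f\|_2^2+\mathcal E),\qquad\mathcal E:=\sum_{R>K^N}\sum_Q\mathcal E_Q .
\end{equation}

It remains to bound $\mathcal E$. Let $F_R=\sum_QF_Q$. Since $E_{Q,\vartheta}\subset Q^*$, we have $\|F_R\|_2^2\lesssim\sum_Q\mathcal E_Q$. We claim that
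\begin{equation}\label{cross}
\sum_{R'>R}|\langle F_R,F_{R'}\rangle|\lesssim W^{-2}\|X\| .
\end{equation}
Let $E_\vartheta=\bigcup_QE_{Q,\vartheta}$. The left side is bounded by a constant times the sum of
\[
\int_{|y-y_{\vartheta'}(z')|_{\vartheta'}\le K}|\check b_{\vartheta'}|*|\check b_\vartheta|*\one_{E_\vartheta}(y)\,dy
\]
over $R'>R$, $z'\in X_{R'}$, $\vartheta'\in\Theta_{R'^{-1/2}}$ and the $O(1)$ directions $\vartheta$ with $\Gamma_\vartheta\cap\Gamma_{\vartheta'}\neq\emptyset$. By \eqref{fine} and \eqref{pack}, this integral is at most a constant times
\[
|E_\vartheta\cap\mathcal P|+W^{-2}R'^{(d-1)/2},\qquad\mathcal P:=\{y:|y-y_{\vartheta'}(z')|_{\vartheta'}\le2W\}.
\]
The second terms add up to $O(W^{-2}\|X\|)$.

For the first terms, write $y\in\mathcal P$ as $x'+r\omega'$. Then $|r-t'|\lesssim W^2$ and $|\omega'-\vartheta'|\lesssim WR'^{-1/2}$. In particular, for given $z'$ the point $y$ is counted $O(W^{d-1})$ times. Suppose also that $y\in E_{Q,\vartheta}$. Then there are $z\in X_Q$ and $\omega\notin\Omega_z^Q$ for which $v=y_\omega(z)-y_{\omega'}(z')$ satisfies
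\[
|\omega-\omega'|\lesssim WR^{-1/2},\qquad|v|\lesssim WR^{1/2},\qquad|v\cdot\omega|\lesssim W^2 .
\]
Thus $z'\in X^Q$, and Corollary \ref{inv} forces $\omega'\in\Omega_{z'}^Q$. By \eqref{exc}, the first terms add up to $O(W^{d+1-10d}\|X\|)$. This proves \eqref{cross}.

Summing \eqref{cross} over $R$, we obtain
\[
\mathcal E=\Big\langle\sum_RF_R,f\Big\rangle\lesssim\|f\|_2\big(\mathcal E+K^{-2}\|X\|\big)^{1/2},
\]
so $\mathcal E\lesssim\|f\|_2^2+K^{-2}\|X\|$. Insert this in \eqref{almost}. Since $\mu^{p_0}\geq1/K$, the term with $\|X\|$ is absorbed when $C_2$ is large. We are left with
\[
\|X\|\lesssim K^\epsilon\mu^{-p_0}\|f\|_2^2\le(C_2A)^{1/2}\mu^{-p}\|f\|_2^2 .
\]
Hence $A\lesssim(C_2A)^{1/2}$, and $A$ is bounded independently of $R_*$.
\end{proof}

\section{The sufficient part in Theorem \ref{main}}\label{suf}

Let $\psi_0$ be smooth and radial, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\geq2$. Take $\beta=\psi_0-\psi_0(2\,\cdot)$. As in \cite{LYZ}, put $A_{t,0}^\alpha=A_t^\alpha\psi_0(tD)$ and $A_{t,k}^\alpha=A_t^\alpha\beta(2^{-k}tD)$ for $k\geq1$, and write $\A_k^\alpha$ for these families. By \cite[Lemmas 2.1, 3.1 and Corollary 3.4]{LYZ},
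\begin{equation}\label{low}
\|V_q(\A_0^\alpha f)\|_p\lesssim\|f\|_p\qquad(\alpha\in\mathbb C,\ q>2,\ 1<p<\infty).
\end{equation}
The argument of that paper also gives the open range under $\LS(p_0)$.

\begin{lem}\label{open}
Assume $\LS(p_0)$. Let $p_0\le p<\infty$, or let $2\le p<\infty$ if $p_0=p_d$. If $q>2$ and $\Re\alpha>\alpha(p,q)$, then $V_q(\A^\alpha)$ is bounded on $L^p$.
\end{lem}

\begin{proof}
We may assume $q<\infty$. Let $\gamma=\min\{(d-1)/2,d/p\}$. Interpolate $\LS(p_0)$ with the elementary $L^2$ and $L^\infty$ bounds, and use \eqref{bes}. For $s=p$, and hence also for $s=2$, this gives
\[
\Big\|\Big(\int_1^2\big(|A_{t,k}^\alpha f|+2^{-k}|t\partial_tA_{t,k}^\alpha f|\big)^s\frac{dt}t\Big)^{1/s}\Big\|_p\lesssim2^{k(\epsilon-\gamma-\Re\alpha)}\|f\|_p .
\]
Exactly as in \cite[Lemmas 3.5 and 3.7]{LYZ}, the interval $[1,2]$ can be replaced by $(0,\infty)$. For $s=p$ this is the Littlewood--Paley inequality, and for $s=2$ it is \cite[Lemma 2.2]{LYZ}, which costs a power of $k$. The embedding \cite[Lemma 2.6]{LYZ} and interpolation then bound the short $s$-variation of $\A_k^\alpha$ on $L^p$ by $C2^{k(1/s+\epsilon-\gamma-\Re\alpha)}$ for $2\le s\le p$. This is summable in $k$ for $s=\min\{p,q\}$. The variation over dyadic $t$ is bounded by \cite[Proposition 3.2]{LYZ}, since $\Re\alpha>(1-d)/p$.
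\end{proof}

We turn to the inequality in Theorem \ref{lor}. By \eqref{low}, it suffices to estimate
\[
\mathcal V(x):=\|t\mapsto H_tf(x)\|_{v_q},\qquad H_t:=A_t^\alpha-A_{t,0}^\alpha .
\]
Write $H_tf(x)=\sum_{n\in\mathbb Z}F_n(x,t)$, where $F_n(\cdot,t)=H_t\beta(2^{1-n}D)f$. Note that $F_n=0$ for $t\le2^{-n}$.

Let $\mathcal D$ be the set of dyadic cubes $\Delta=Q\times I$ with $I=[\lambda\ell,(\lambda+1)\ell)$, where $\ell$ is the side and $\lambda=\lambda(\Delta)\geq1$. For $\ell=2^{-n}$ put
\[
c(\Delta):=\sum_{|\gamma|\le2}\ell^{|\gamma|}\sup_\Delta|\partial_{x,t}^\gamma F_n|,\qquad\tilde c(\Delta):=\lambda^{\Re\alpha}c(\Delta),\qquad w(\Delta):=|Q|\lambda^{d-1}.
\]
Let $\mathcal D_m(\Delta)$ be the set of dyadic subcubes of $\Delta$ of side $2^{-m}\ell$. These satisfy $\lambda(\Delta')\approx2^m\lambda(\Delta)$.

\begin{lem}\label{gam}
Assume $\LS(p_0)$. Let $p_0<r<p<\infty$, $1\le q\le\infty$ and
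\[
G_m(\Delta):=\Big(2^{-m}\sum_{\Delta'\in\mathcal D_m(\Delta)}\tilde c(\Delta')^r\Big)^{1/r}.
\]
Then $\|G_m\|_{\ell^{p,q}(\mathcal D,w)}\lesssim\|f\|_{L^{p,q}}$, uniformly in $m\geq0$.
\end{lem}

\begin{proof}
By \eqref{bes}, \eqref{loc}, Theorem \ref{els} and scaling,
\begin{equation}\label{Lr}
\sum_{\Delta}w\,G_m^r\lesssim\sum_\Delta w\,\tilde c^{\,r}\lesssim\sum_n\|\beta_1(2^{1-n}D)f\|_r^r\lesssim\|f\|_r^r .
\end{equation}
Next let $|f|\le1$, and fix $\Delta$ of side $\ell$. Let $E$ be the $C\ell$-neighborhood of the sphere of its center, so that $|E|\lesssim w(\Delta)$. By \eqref{Lr}, $f\one_E$ contributes $O(1)$ to $G_m(\Delta)$. By \eqref{bes} and \eqref{ker}, the rest of $f$ contributes $O_N(2^{-mN})$ to each $\tilde c(\Delta')$. So the sublinear map $f\mapsto G_m$ is also bounded from $L^\infty$ to $\ell^\infty$. Real interpolation finishes the proof.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem \ref{lor} for $q=p$]
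Here $\Re\alpha=(1-d)/p$. Choose $r$ with $\max\{p_0,p-1\}<r<p$. Fix $x$. Let $c_n(t)=c(\Delta)$ if $(x,t)\in\Delta\in\mathcal D$ and $\Delta$ has side $2^{-n}$, and let $c_n(t)=0$ if there is no such cube. Put
\[
\Sigma(x,I):=\sup_{t\in I}\sum_{2^{-n}\le|I|}c_n(t).
\]
For an increasing sequence with $h_i=t_{i+1}-t_i$,
\[
|H_{t_{i+1}}f(x)-H_{t_i}f(x)|\le\sum_{t\in\{t_i,t_{i+1}\}}\sum_n\min\{1,2^nh_i\}\,c_n(t).
\]
Raise this to the power $p$. For the terms with $2^nh_i<1$ use Jensen's inequality. For the others use
\[
\Big(\sum_{n\geq n_0}c_n\Big)^p\le p\sum_{n\geq n_0}c_n\Big(\sum_{n'\geq n}c_{n'}\Big)^{p-1}.
\]
For a fixed $I$, the sum of $\min\{1,h_i/|I|\}$ over those $i$ with $t_i\in I$ or $t_{i+1}\in I$ is at most $3$. Therefore
\[
\mathcal V(x)^p\lesssim\sum_{Q\times I\in\mathcal D,\ Q\ni x}c(Q\times I)\,\Sigma(x,I)^{p-1}.
\]
For $\Delta=Q\times I$, Minkowski's inequality gives
\[
\Big(\frac1{|Q|}\int_Q\Sigma(x,I)^rdx\Big)^{1/r}\le\sum_{m\geq0}b_m(\Delta),\qquad b_m(\Delta)^r:=2^{-md}\sum_{\Delta'\in\mathcal D_m(\Delta)}c(\Delta')^r .
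\]
As $b_0=c$ and $p-1<r$, we get $\|\mathcal V\|_p^p\lesssim\sum_\Delta|Q|\big(\sum_mb_m(\Delta)\big)^p$. Finally,
\[
b_m(\Delta)\approx2^{-m(d-1)(1/r-1/p)}\lambda(\Delta)^{(d-1)/p}G_m(\Delta),
\]
so Lemma \ref{gam} gives $\|\mathcal V\|_p\lesssim\|f\|_p$.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem \ref{lor} for $q<p$]
Choose $r$ with $\max\{p_0,q\}<r<p$. By Lemma \ref{open}, $V_q(\A^\alpha)$ is bounded on $L^r$, so $\mathcal V\in L^r$. By the Fefferman--Stein inequality \cite{FS}, it suffices to bound the dyadic sharp function $\mathcal V^\sharp$ in $L^p$; compare \cite{BORSS}. For a dyadic cube $Q\subset\R^d$ of side $\ell=2^{-n_0}$, let $\Delta_\lambda=Q\times[\lambda\ell,(\lambda+1)\ell)$ and
\[
D_m(Q)^q:=2^{-md}\sum_{\lambda\geq1}\ \sum_{\Delta'\in\mathcal D_m(\Delta_\lambda)}c(\Delta')^q .
\]
Fix $x\in Q$. For $y\in Q$, the number $\mathcal V(y)$ differs from $\|\sum_{n<n_0}F_n(x,\cdot)\|_{v_q}$ by at most
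\[
\|H_tf(y)\|_{v_q((0,\ell])}+\sum_{n\geq n_0}\|F_n(y,\cdot)\|_{v_q([\ell,\infty))}+\sum_{n<n_0}\|F_n(y,\cdot)-F_n(x,\cdot)\|_{v_q}.
\]
Average over $y\in Q$, and let $\mathcal M$ be the Hardy--Littlewood maximal operator. For $t\le\ell$, $A_t^\alpha f(y)$ depends only on the values of $f$ on $5Q$. So the $L^r$ bound controls the first term by
\[
\mathcal M(|f|^r)(x)^{1/r}+\mathcal M(V_q(\A_0^\alpha f))(x).
\]
The term $n=n_0+m$ contributes $O(D_m(Q))$. The term $n=n_0-i$ contributes $O(2^{-i}D_0(Q^{(i)}))$, where $Q^{(i)}$ is the $i$th ancestor of $Q$. Thus
\[
\|\mathcal V^\sharp\|_p\lesssim\|f\|_p+\sum_{m\geq0}\Big(\sum_Q|Q|D_m(Q)^p\Big)^{1/p}.
\]
Since $c^q=\lambda^{dq/p-1}\tilde c^{\,q}$, H\"older's inequality over the $2^{m(d+1)}$ cubes of $\mathcal D_m(\Delta_\lambda)$ gives
\[
D_m(Q)^q\lesssim2^{-mdq(1/r-1/p)}\sum_{\lambda\geq1}\lambda^{-d(1-q/p)}G_m(\Delta_\lambda)^q\,\lambda^{d-1}.
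\]
With respect to the weight $\lambda^{d-1}$, the sequence $\lambda^{-d(1-q/p)}$ lies in $\ell^{(p/q)',\infty}$. By H\"older's inequality in Lorentz spaces,
\[
|Q|^{1/p}D_m(Q)\lesssim2^{-md(1/r-1/p)}\|G_m\|_{\ell^{p,q}(\{\Delta_\lambda\}_\lambda,w)} .
\]
As $Q$ varies, the families $\{\Delta_\lambda\}_\lambda$ partition $\mathcal D$. Since $q\le p$, Minkowski's inequality bounds the $\ell^p$ sum over $Q$ of the last norms by $\|G_m\|_{\ell^{p,q}(\mathcal D,w)}$. Lemma \ref{gam} and $\|f\|_p\lesssim\|f\|_{L^{p,q}}$ complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (ii) and (iii)]
Conditions $(\mathrm b_1)$ and $(\mathrm b_5)$ are covered by Theorem A. Lemma \ref{open} covers $(\mathrm b_2)$, $(\mathrm b_3)$ and the strict case of $(\mathrm b_4)$ in the stated ranges. Equality in $(\mathrm b_4)$ follows from Theorem \ref{lor} with $q=p$, because $\|\cdot\|_{v_q}$ decreases in $q$. The unconditional statements follow from \cite{GWZ} for $d=2$ and from \cite{BD} for $d\geq3$.
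\end{proof}

\section{Necessary conditions}\label{nec}

By Theorem A, only boundary cases remain to be excluded. The first example also proves the negative statement in Theorem \ref{lor}.

\begin{prop}\label{n1}
Let $1<p<\infty$, $2<q<s\le\infty$ and $\Re\alpha=1/q-d/p$. Then $V_q(\A^\alpha)$ does not map $L^{p,s}$ to $L^{p,\infty}$.
\end{prop}

\begin{proof}
Let $f(y)=|y|^{-d/p}e(|y|)\chi(|y|)$, where $0\le\chi\le1$ is smooth, supported in $[1/2,2T]$ and equal to $1$ on $[1,T]$. Then $\|f\|_{L^{p,s}}\lesssim(\log T)^{1/s}$. Let $\widehat k(\xi)=b(|\xi|)$, where $b\in C_c^\infty(1/2,2)$ and $b(1)=1$. By \eqref{bes} and \eqref{ker}, for $t\geq2$,
\[
A_t^\alpha k(y)=t^{1-d-\alpha}\big[\zeta(t-|y|)+O\big(t^{-1}(1+|t-|y||)^{-N}\big)\big],
\]
where $\zeta$ is a Schwartz function with $\widehat\zeta(1)\neq0$. In polar coordinates this gives
\[
A_t^\alpha(f*k)(0)=c\,t^{-\alpha-d/p}\big(e(t)+O(1/t)\big),\qquad2\le t\le T/2,
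\]
with $c\neq0$. Between consecutive large points of $\frac12\mathbb Z$ the increment is at least $c't^{-1/q}$. By Minkowski's inequality,
\[
(\log T)^{1/q}\lesssim\int|k(y)|\,V_q(\A^\alpha f)(y)\,dy\lesssim\|V_q(\A^\alpha f)\|_{L^{p,\infty}} .
\]
Now let $T\to\infty$.
\end{proof}

For real $\alpha$, the next statement is contained in \cite{NRS}.

\begin{prop}\label{n2}
If $2\le p<\infty$ and $\Re\alpha=1/p-(d-1)/2$, then $V_\infty(\A^\alpha)$ is unbounded on $L^p$.
\end{prop}

\begin{proof}
Here $\Re\alpha_d=1/p$. Take $b\in C_c^\infty(1,2)$ with $\int r^{-\alpha_d}b(r)\,dr=1$. Let
\[
f(x)=\psi_0(x/10)\sum_{k=1}^N2^{k\alpha_d}\,\check b(2^kx_1).
\]
Then $|f(x)|\lesssim\min\{2^{N/p},|x_1|^{-1/p}\}$, so $\|f\|_p\lesssim N^{1/p}$. For $|x|\le2$ and $1\le t\le4$ the cutoff does not affect $A_t^\alpha f(x)$, and \eqref{bes} gives
\[
A_t^\alpha f(x)=t^{-\alpha_d}\sum_{k=1}^N\sum_\pm c_\pm\int r^{-\alpha_d}b(r)e(2^kr(x_1\pm t))\,dr+O(1).
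\]
Suppose also that $x_1\le-1$. Then this equals $c_+t^{-\alpha_d}N+O(1)$ at $t=-x_1$, and it is $O(1)$ at $t=4$. Hence $\|V_\infty(\A^\alpha f)\|_p\gtrsim N$ for large $N$.
\end{proof}

The last example follows Fefferman's argument for the ball multiplier \cite{Fef}. Beltran, Carbery, Roncal and Seeger \cite{BCRS} used that argument for $d=2$, $\alpha=0$ and $q=2$.

\begin{prop}\label{n3}
If $2<p,q<\infty$ and $\Re\alpha=1/q-(d-1)/2$, then $V_q(\A^\alpha)$ is unbounded on $L^p$.
\end{prop}

\begin{proof}
Suppose it is bounded. Take $0\le\psi\in C_c^\infty(1,3)$ equal to $1$ on $[3/2,5/2]$, and put
\[
L_Rf:=R^{\alpha_d}\int\psi(t)t^{\alpha_d}e(-Rt)\big(A_t^\alpha-A_{t+1/(2R)}^\alpha\big)f\,dt .
\]
We have $\int|a(t+h)-a(t)|^qdt\le h\|a\|_{v_q}^q$ and $\Re\alpha_d=1/q$. Hence $|L_Rf|\lesssim V_q(\A^\alpha f)$. So the operators $L_R$ are uniformly bounded on $L^p$, and their multipliers are uniformly bounded.

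By \eqref{bes}, for $\omega\in\Sp$ the multiplier of $L_R$ at $\xi+R\omega$ tends to $2c_+\int\psi(t)e(t\xi\cdot\omega)\,dt$ as $R\to\infty$. Let $S_\omega f(x):=\int\psi(t)f(x+t\omega)\,dt$. Apply the Marcinkiewicz--Zygmund inequality for $L_R$ to the functions $e(R\omega_i\cdot x)f_i(x)$. By Fatou's lemma,
\[
\Big\|\Big(\sum_i|S_{\omega_i}f_i|^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum_i|f_i|^2\Big)^{1/2}\Big\|_p .
\]
For any $\epsilon>0$ there are rectangles $T_i\subset\R^2$, of length $1$ in directions $\omega_i$, such that $\sum|T_i|=1$, $|\bigcup T_i|<\epsilon$ and the translates $T_i+2\omega_i$ are disjoint \cite[Chapter X, Theorem 1]{Stein93}. Let $f_i$ be the indicator of $(T_i+2\omega_i)\times[0,1]^{d-2}$. Then the right side equals $1$. Since $S_{\omega_i}f_i\geq1/2$ on $T_i\times[0,1]^{d-2}$, H\"older's inequality shows that the left side is at least $\frac12\epsilon^{1/p-1/2}$. This is impossible for small $\epsilon$.
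\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (i)]
Propositions \ref{n2} and \ref{n3} exclude equality in $(\mathrm b_2)$. Proposition \ref{n1} with $s=p$ excludes it in $(\mathrm b_3)$. By Theorem A, the only case left is $p=q=\infty$ with $\Re\alpha=0$ and $\alpha\neq0$. On $1<|y|<2$, the kernel of $A_2^\alpha-A_1^\alpha$ is $2^{-d}(1-|y|^2/4)^{\alpha-1}/\Gamma(\alpha)$, which is not integrable. So $A_2^\alpha-A_1^\alpha$ is unbounded on $L^\infty$, and hence so is $V_\infty(\A^\alpha)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCRS} D.~Beltran, A.~Carbery, L.~Roncal, and A.~Seeger. A lower bound for a variation norm operator associated with circular means. \emph{arXiv:2602.15528}, 2026.

\bibitem{BORSS} D.~Beltran, R.~Oberlin, L.~Roncal, A.~Seeger, and B.~Stovall. Variation bounds for spherical averages. \emph{Math. Ann.}, 382:459--512, 2022.

\bibitem{Bou86} J.~Bourgain. Averages in the plane over convex curves and maximal operators. \emph{J. Analyse Math.}, 47:69--85, 1986.

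\bibitem{Bou89} J.~Bourgain. Pointwise ergodic theorems for arithmetic sets. \emph{Inst. Hautes \'Etudes Sci. Publ. Math.}, 69:5--45, 1989.

\bibitem{BD} J.~Bourgain and C.~Demeter. The proof of the $l^2$ decoupling conjecture. \emph{Ann. of Math. (2)}, 182:351--389, 2015.

\bibitem{Cla} L.~Cladek. Radial Fourier multipliers in $\R^3$ and $\R^4$. \emph{Anal. PDE}, 11:467--498, 2018.

\bibitem{Fef} C.~Fefferman. The multiplier problem for the ball. \emph{Ann. of Math. (2)}, 94:330--336, 1971.

\bibitem{FS} C.~Fefferman and E.~M. Stein. $H^p$ spaces of several variables. \emph{Acta Math.}, 129:137--193, 1972.

\bibitem{G6} S.~Gan, S.~Guo, L.~Guth, T.~L.~J. Harris, D.~Maldague, and H.~Wang. On restricted projections to planes in $\R^3$. \emph{arXiv:2207.13844}, 2022.

\bibitem{GSW} L.~Guth, N.~Solomon, and H.~Wang. Incidence estimates for well spaced tubes. \emph{Geom. Funct. Anal.}, 29:1844--1863, 2019.

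\bibitem{GWZ} L.~Guth, H.~Wang, and R.~Zhang. A sharp square function estimate for the cone in $\R^3$. \emph{Ann. of Math. (2)}, 192:551--581, 2020.

\bibitem{HNS} Y.~Heo, F.~Nazarov, and A.~Seeger. Radial Fourier multipliers in high dimensions. \emph{Acta Math.}, 206:55--92, 2011.

\bibitem{JSW} R.~L. Jones, A.~Seeger, and J.~Wright. Strong variational and jump inequalities in harmonic analysis. \emph{Trans. Amer. Math. Soc.}, 360:6711--6742, 2008.

\bibitem{Lep} D.~L\'epingle. La variation d'ordre $p$ des semi-martingales. \emph{Z. Wahrscheinlichkeitstheorie und Verw. Gebiete}, 36:295--316, 1976.

\bibitem{LYZ} W.~Li, D.~Yang, and F.~Zhang. Variational inequalities for generalized spherical means. \emph{arXiv:2404.00430}, 2024.

\bibitem{LSSY} N.~Liu, M.~Shen, L.~Song, and L.~Yan. $L^p$ bounds for Stein's spherical maximal operators. \emph{arXiv:2303.08655}, 2023.

\bibitem{MO} D.~Maldague and A.~Ortiz. Tangency counting for well-spaced circles. \emph{arXiv:2504.14118}, 2025.

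\bibitem{MYZ} C.~Miao, J.~Yang, and J.~Zheng. On local smoothing problems and Stein's maximal spherical means. \emph{Proc. Amer. Math. Soc.}, 145:4269--4282, 2017.

\bibitem{NRS} A.~Nowak, L.~Roncal, and T.~Z. Szarek. Endpoint estimates and optimality for the generalized spherical maximal operator on radial functions. \emph{Commun. Pure Appl. Anal.}, 22:2233--2277, 2023.

\bibitem{OAI} OpenAI. Local smoothing for the Euclidean wave equation. Preprint, 25 October 2026.

\bibitem{Ron} L.~Roncal. Stein's generalized spherical maximal operator. \emph{arXiv:2611.05154}, 2026.

\bibitem{Stein76} E.~M. Stein. Maximal functions. I. Spherical means. \emph{Proc. Nat. Acad. Sci. U.S.A.}, 73:2174--2175, 1976.

\bibitem{Stein93} E.~M. Stein. \emph{Harmonic Analysis: Real-variable Methods, Orthogonality, and Oscillatory Integrals}. Princeton University Press, 1993.

\bibitem{Tao} T.~Tao. The Bochner--Riesz conjecture implies the restriction conjecture. \emph{Duke Math. J.}, 96:363--375, 1999.

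\bibitem{Wang} X.~Wang. OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective. \emph{arXiv:2611.30274}, 2026.

\bibitem{Wat} G.~N. Watson. \emph{A Treatise on the Theory of Bessel Functions}. Cambridge University Press, 1995.

\bibitem{Wolff} T.~Wolff. Local smoothing type estimates on $L^p$ for large $p$. \emph{Geom. Funct. Anal.}, 10:1237--1288, 2000.

\end{thebibliography}

\end{document}
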